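# Exact asymptotic efficiency under (ε, δ)-differential privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact asymptotic minimax constant for parametric estimation under central $(\varepsilon,\delta)$-differential privacy, including pure privacy, over all mechanisms. The constant is given by convex programs that do not involve the sample size, and one estimator attains it uniformly on compact sets. When privacy dominates sampling error, we evaluate it in closed form for every scalar target. We also find its limit for a large number $p$ of parameters. Under moment conditions on the score, and for $\delta=o(\varepsilon)$, the optimal error is $(1+o(1))\,p/(n\varepsilon)$ in the total variation norm. If the length of the score concentrates, the optimal mean squared error in the Fisher metric is $(2\pi+o(1))\,p^2/(n\varepsilon)^2$. These values are attained by a mechanism that removes the factor two from the exponential mechanism. Adding noise to a sample moment, which is efficient under concentrated privacy, can lose a power of $p$.

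## 1. Introduction

### Previous results

Cai and Li [1] found the exact minimax constant for quadratic loss under zero-concentrated differential privacy (zCDP) and Gaussian DP. It is attained by adding Gaussian noise to the mean of a bounded statistic. They pose the corresponding theory for the standard definition, $(\varepsilon,\delta)$-DP, as an open problem. Since $\varepsilon$-DP implies $(\varepsilon^2/2)$-zCDP, their constant is a lower bound under pure DP. We will see that it is not sharp.

For $(\varepsilon,\delta)$-DP itself, three kinds of results were known.

- **Rates.** Minimax rates, including the order $p/(n\varepsilon)$, are known up to constant or logarithmic factors [2–5]. McMillan, Smith and Ullman [6] obtain local rates for one-parameter problems, again up to constants, and leave the multivariate theory open. At high privacy their rates are governed by total variation, as in local privacy [7].
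- **Free privacy.** If the budget is large enough, the classical Fisher bound is attained [8].
- **Fixed queries.** Sharp results exist for releasing a count and for the noise added to a given query [9–14]. They do not identify the best mechanism for a general statistical model.

### What is new

- Theorem 1 gives the exact constant in every fixed dimension, for every ratio $\delta/\varepsilon$, and for general homogeneous losses. It covers both the privacy-dominated regime and the regime where privacy and sampling errors are comparable. This solves the problem posed in [1].
- Theorem 2 gives a closed form for scalar targets and a compact variational formula for vector targets when privacy dominates.
- Theorem 3 evaluates that formula for large $p$. The answer does not depend on the model.
- Proposition 4 shows that the main structural conclusion of [1], the efficiency of noisy sample moments, fails under the standard definition.

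As in [1], the sample size tends to infinity with $p$ fixed. Theorem 3 then lets $p\to\infty$ in the resulting constant. We make no claim about computational efficiency. When privacy and sampling errors are comparable, our formula is variational only.

## 2. Setting and results

Let $\Omega$ be a standard Borel space. For a signed measure $m$ put $\|m\|=\frac12|m|(\Omega)$, so that $\|P-Q\|$ is the total variation distance.

Let $\Theta\subset\mathbb R^p$ be open. Assume that $\theta\mapsto P_\theta$ is continuously differentiable in this norm, with derivative $h\mapsto (h\cdot s_\theta)P_\theta$. Assume also that
$$\|h\|_\theta:=\tfrac12\,\mathbb E_\theta|h\cdot s_\theta|>0\qquad(h\ne0).$$
We call this the *total variation norm*, since it equals $\|P_{\theta+h}-P_\theta\|$ to first order. When $\theta$ is fixed we write $P=P_\theta$, $s=s_\theta$ and $s_h=h\cdot s$. The Euclidean norm is $|\cdot|$.

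The target $\psi:\Theta\to\mathbb R^k$ is $C^1$, with surjective derivative $B=B_\theta$. The loss $\ell_\theta(t)$ is jointly continuous and positive for $t\neq0$. It satisfies $\ell_\theta(ct)=c^b\ell_\theta(t)$ for $c>0$, where $b$ is a positive integer.

An estimator $\hat\psi$ is $(\varepsilon,\delta)$-DP if $\Pr(\hat\psi\in A\mid S)\le e^\varepsilon\Pr(\hat\psi\in A\mid S')+\delta$ for all Borel $A$ and all $S,S'\in\Omega^n$ differing in one record. Put $a_n=\varepsilon_n+\delta_n$, and assume
$$r_n:=na_n\to\infty,\qquad \sqrt n\,a_n\to\gamma\in[0,\infty),\qquad \delta_n/a_n\to\kappa\in[0,1].\tag{1}$$
Up to subsequences, these are all the budgets of interest. If $r_n$ is bounded, consistent estimation is impossible. If $\sqrt n\,a_n\to\infty$, noise of order $1/r_n$ is negligible compared with sampling error. The case $\gamma=0$ is the *privacy-dominated* regime.

For $n$ independent observations and $A\subset\Theta$, define
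$$\mathcal M_n(A)=r_n^b\inf_{\hat\psi\ (\varepsilon_n,\delta_n)\text{-DP}}\ \sup_{\theta\in A}\mathbb E_\theta\,\ell_\theta(\hat\psi-\psi(\theta)).$$

### The limit problem

Call a Markov kernel $K$ from a normed space to $\mathbb R^k$ **$\kappa$-private** if, for all $x,y$ and Borel $A$,
$$K(A\mid x)\le e^{(1-\kappa)t}K(A\mid y)+\kappa\int_0^te^{(1-\kappa)u}\,du,\qquad t=\|x-y\|.\tag{2}$$
For $\kappa=0$ this is metric privacy [15].

Let $\Pi=(A_j)$ be a finite measurable partition of $\Omega$ with $q_j=P_\theta(A_j)>0$. Let $X_\Pi$ be the space of vectors $(x_j)$ with sum zero, with norm $\frac12\sum|x_j|$. Put $(Dh)_j=\int_{A_j}s_h\,dP$, and let $G\sim N(0,\operatorname{diag}q-qq^\top)$. Define
$$V_R(\theta)=\inf_\Pi\ \inf_{K}\ \sup_{|h|\le R}\ \mathbb E\int\ell_\theta(t-Bh)\,K(dt\mid Dh+\gamma G),\qquad V(\theta)=\sup_RV_R(\theta),$$
where $K$ ranges over the $\kappa$-private kernels on $X_\Pi$. The minimization over $K$ is a convex program. Write $\mathsf B(\theta,r)$ for a closed Euclidean ball.

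**Theorem 1 (exact constant).** Assume (1).

**(a)** If $\theta_n\to\theta$ and $R$ is fixed, then $\mathcal M_n(\mathsf B(\theta_n,R/r_n))\to V_R(\theta)$.

**(b)** $V$ is finite and continuous. If $R_n\to\infty$ and $R_n/r_n\to0$, then $\mathcal M_n(\mathsf B(\theta,R_n/r_n))\to V(\theta)$.

**(c)** Let $U\neq\emptyset$ be open, with compact closure $\bar U\subset\Theta$ on which the model is identifiable. There are $(\varepsilon_n,\delta_n)$-DP estimators with
$$\limsup_n\ \sup_{\theta\in\bar U}\big[r_n^b\,\mathbb E_\theta\ell_\theta(\hat\psi_n-\psi(\theta))-V(\theta)\big]\le0,$$
and $\mathcal M_n(U)\to\sup_UV$.

In particular, every $\delta_n=o(\varepsilon_n)$ gives exactly the constant of pure DP. Under (1), this includes every $\delta_n=O(1/n)$.

### The privacy-dominated constant

Fix $\theta$. Let $L^1_0$ be the space of mean-zero functions in $L^1(P)$, with norm $\frac12\int|x|\,dP$. Let $\mathcal Y$ be its quotient by the nuisance scores $\{s_h:Bh=0\}$. We identify $\mathbb R^k$ with a subspace of $\mathcal Y$ through $Bh\mapsto[s_h]$. The induced norm is
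$$\|t\|_\psi=\min\{\|h\|_\theta:Bh=t\}.$$

Let $\xi_\kappa$ have density $\frac{1+\kappa}2e^{-(1-\kappa)|y|}$ on the symmetric interval where this has total mass one. Thus $\xi_0$ is Laplace and $\xi_1$ is uniform. For $\kappa>0$ the density equals $\kappa$ at the endpoints. Write $(k)_b=k(k+1)\cdots(k+b-1)$.

**Theorem 2.** Let $\gamma=0$.

**(a)** If $k=1$ and $\ell(t)=|t|^b$, then for every $\kappa$,
$$V=\frac{\mathbb E|\xi_\kappa|^b}{J^b},\qquad J=\tfrac12\min_{Bh=1}\mathbb E|h\cdot s|.$$

**(b)** If $\kappa=0$, then for every $k$,
$$V=\min\Big\{\int_{\mathbb R^k}\ell(t)f(t)\,dt\ :\ \log f\text{ is 1-Lipschitz on }\mathcal Y,\ \int_{\mathbb R^k}f(y+t)\,dt=1\ \text{ for all }y\in\mathcal Y\Big\}.$$
Moreover,
$$V\ge\Big(\frac{\operatorname{vol}\{\|t\|_\psi\le1\}}{\operatorname{vol}\{\ell\le1\}}\Big)^{b/k}(k)_b.\tag{3}$$

**(c)** If $\kappa=0$ and $\ell=\|\cdot\|_\psi^b$, then $(k)_b\le V\le2^b(k)_b$. The lower bound is attained if $k=1$ or if the model is a full categorical model. It is strict if $\psi(\theta)=\theta$, $p\ge2$, and $P(s_v=0)=0$ for all $v\ne0$.

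The upper bound in (c) comes from the exponential mechanism. Part (c) shows that, for continuous multivariate models, some loss relative to the volume bound is unavoidable. The next theorem shows that this loss vanishes as $p$ grows.

### The universal constant

**Theorem 3.** Let $\gamma=\kappa=0$ and $\psi(\theta)=\theta$. Consider models and base points indexed by $p\to\infty$, parametrized so that $\mathbb Ess^\top=I_p$. Suppose that, for a fixed constant $A$,
$$\mathbb E(h\cdot s)^4\le A^4|h|^4\ \text{ for all }h,\qquad P\big(0<|s|^2<p/\log p\big)\to0.$$

**(a)** For $\ell=\|\cdot\|_\theta^b$, we have $V\sim p^b$.

**(b)** If also $|s|^2/p\to1$ in probability, then for $\ell=|\cdot|^b$ we have $V\sim(\sqrt{2\pi}\,p)^b$.

The table lists consequences for $\gamma=\kappa=0$. In each row the local minimax risk is asymptotic to $V/(n\varepsilon)^b$.

| Model | Loss | $V$ |
|---|---|---|
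| $N(\theta,\sigma^2)$ | squared error | $4\pi\sigma^2$ |
| Categorical, $m$ cells | total variation | $m-1$ |
| $N_p(\theta,\sigma^2I)$ | squared Euclidean | $\sim2\pi\sigma^2p^2$ |
| Linear regression, design $N_p(0,I)$, noise $N(0,\sigma^2)$ | squared Euclidean | $\sim\pi^2\sigma^2p^2$ |
| $N_d(0,\Sigma)$ | $\lVert\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\rVert_F^2$ | $\sim\pi d^4$ |

The regression row uses Theorem 3(a) and $\|h\|_\theta=|h|/(\pi\sigma)$. In the last row $p=d(d+1)/2$, the loss is twice the squared Fisher norm, and the fourth-moment condition is Gaussian hypercontractivity.

For Gaussian means, the pure DP constant exceeds the constant of [1] at $\rho=\varepsilon^2/2$ by a factor $2$ when $p=1$. The factor tends to $\pi/2$ as $p\to\infty$.

In the limit problem, the moment estimators of [1] take the form $x\mapsto\int\varphi x\,dP+\zeta$, where $\mathbb E\varphi s^\top=I_p$ and the noise $\zeta$ does not depend on $x$. No choice of statistic and noise makes them efficient here for large $p$.

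**Proposition 4.** Let $s\sim N(0,I_p)$, and let $\varphi:\Omega\to\mathbb R^p$ be bounded with $\mathbb E\varphi s^\top=I_p$. If $x\mapsto\int\varphi x\,dP+\zeta$ is $0$-private on $L^1_0$, then $\mathbb E|\zeta|^2\ge c\,p^{7/3}$ for an absolute constant $c>0$.

## 3. Proof of Theorem 1

The argument follows Le Cam's method of limit experiments. Freezing the distribution within cells, and localizing in two stages, are taken from [1].

### Elementary facts

**(P1)** The class of $\kappa$-private kernels is closed under post-processing, mixtures, and 1-Lipschitz maps of the input. It is also closed under pointwise weak limits, because (2) is equivalent to the same inequality for continuous $[0,1]$-valued test functions. Applying (2) along a finely divided segment gives
$$\|K(\cdot\mid x)-K(\cdot\mid y)\|\le\|x-y\|.$$

**(P2)** For an $(\varepsilon_n,\delta_n)$-DP mechanism, changing one record moves the output law by at most $1-e^{-\varepsilon_n}+\delta_n\le a_n$. By coupling, its output laws under $P^n$ and $Q^n$ are within $r_n\|P-Q\|$.

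**(P3)** Let $c_n$ be the minimum of $1$, $\varepsilon_n/((1-\kappa)a_n)$ and $\delta_ne^{-a_n}/(\kappa a_n)$, omitting any term with zero denominator. Then $c_n\to1$. For $m\geq 1$ and $t\le c_na_n/m$, inequality (2) implies the $(\varepsilon_n/m,\delta_n/m)$-DP inequality.

**(P4)** The kernel $x\mapsto x+\xi_\kappa$ on $\mathbb R$ is $\kappa$-private. Indeed, differentiating the density shows that $u(x)=\Pr(x+\xi_\kappa\in A)$ is Lipschitz with $|u'|\le(1-\kappa)u+\kappa$ almost everywhere. Gronwall's inequality gives (2).

**(P5)** Locally uniformly in $\theta$, the loss $\ell_\theta(t)$ is comparable to $|t|^b$. Suppose the rescaled target lies in a centered ball of radius $O(R)$. Then any action outside a ball of radius $CR$ can be replaced by $0$ without increasing the loss. In problems with $|h|\le R$ we therefore restrict actions to such a ball.

### Part (a), upper bound

Write $P_{n,h}=P_{\theta_n+h/r_n}$, and rescale actions as $t=r_n(\hat\psi-\psi(\theta_n))$. The rescaled loss converges to $\ell_\theta(t-Bh)$, uniformly for bounded $t$ and $h$.

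Fix $\Pi$. Let $N$ be the vector of cell counts and $q^{(n)}$ the vector of cell probabilities under $P_{\theta_n}$. Put $x_n=a_n(N-nq^{(n)})$. If $h_n\to h$, differentiability and the central limit theorem give
$$x_n\Rightarrow Dh+\gamma G\quad\text{under }P_{n,h_n}^n.\tag{4}$$

Given a $\kappa$-private $K$, draw $t$ from $K(\cdot\mid c_nx_n)$. One record moves $x_n$ by at most $a_n$, so this estimator is private by (P3). By (P1) and (4), its risk converges to that of $K$ uniformly on $|h|\le R$. Taking infima over $K$ and $\Pi$ gives the upper bound.

### Part (a), lower bound

Take any sequence of private estimators, and pass to a subsequence realizing the lower limit of their maximal risks. Let $C_R$ bound the rescaled loss. Given $\tau>0$, choose $\Pi$ with $\mathbb E|s-\mathbb E[s\mid\Pi]|\le\tau$. Define
$$P'_{n,h}=\sum_jP_{n,h}(A_j)\,P_{\theta_n}(\cdot\mid A_j).$$
Then
$$r_n\|P'_{n,h}-P_{n,h}\|\to\tfrac12\mathbb E\big|s_h-\mathbb E[s_h\mid\Pi]\big|\le R\tau.$$
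By (P2), replacing $P_{n,h}$ by $P'_{n,h}$ changes the risk by at most $C_RR\tau+o(1)$. It does not change the law of $N$.

Under $P'_{n,h}$, the law of the data given $N$ does not depend on $h$. Let $K_n(\cdot\mid N)$ be the resulting output law. If two count vectors differ by moving one unit, the conditional data laws can be coupled to differ in one record. Hence, for $j=\|N-N'\|$,
$$K_n(A\mid N)\le e^{j\varepsilon_n}K_n(A\mid N')+\delta_n\sum_{i=0}^{j-1}e^{i\varepsilon_n},\qquad\|K_n(\cdot\mid N)-K_n(\cdot\mid N')\|\le ja_n.\tag{5}$$

Since $a_n\to0$ and $r_n\to\infty$, every $x\in X_\Pi$ is a limit of points $a_n(N_n-nq^{(n)})$, with $N_n$ a valid count vector. The action space is compact. Diagonalize over a countable dense set of $x$ and use the second inequality in (5). This yields a further subsequence and a kernel $K$ such that
$$K_n(\cdot\mid N_n)\Rightarrow K(\cdot\mid x)\quad\text{whenever }a_n(N_n-nq^{(n)})\to x.$$

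If $ja_n\to t$, the first inequality in (5) converges to (2). So $K$ is $\kappa$-private. By (4) and the extended continuous mapping theorem, the risk under $P'_{n,h}$ converges to the risk of $K$ for each $h$.

The lower limit of the maximal risks is therefore at least $V_R(\theta)-C_RR\tau$. Letting $\tau\to0$ proves (a).

Because (a) holds along every sequence $\theta_n\to\theta$, the function $V_R$ is continuous, and the convergence is uniform over centers in a compact set.

### Parts (b) and (c)

**First stage.** Consider the measures $(P_\theta-P_{\theta'})/|\theta-\theta'|$ for distinct $\theta,\theta'\in\bar U$. By continuous differentiability they form a relatively compact set. By identifiability and nondegeneracy, its closure excludes $0$.

Take a sufficiently fine finite net of this set, and the partition generated by the Hahn decompositions of its members. The cell probabilities then satisfy
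$$\|q(\theta)-q(\theta')\|\ge c|\theta-\theta'|\quad\text{on }\bar U.$$
Let $m$ be the number of cells.

Fix $\eta\in(0,1)$. Release the cell counts of the first $\lfloor\eta n\rfloor$ records, each with independent noise $m\xi_\kappa/(c_na_n)$. This is $(\varepsilon_n,\delta_n)$-DP by (P3), (P4) and composition. Let $\tilde\theta$ be the minimum-distance estimator over a finite $1/r_n$-net of $\bar U$. Since $r_n=O(\sqrt n)$, every moment of $r_n|\tilde\theta-\theta|$ is bounded uniformly in $n$ and $\theta\in\bar U$.

**Second stage.** On the remaining $n'$ records, use an asymptotically minimax estimator for $\mathsf B(\tilde\theta,R/(n'a_n))$, truncated as in (P5). The two stages use disjoint records, so the whole procedure is $(\varepsilon_n,\delta_n)$-DP.

Part (a) applies to the second stage with $\gamma$ replaced by $\gamma\sqrt{1-\eta}$. This replacement cannot increase $V_R$, since a kernel may add Gaussian noise to its own input.

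If $\theta$ lies outside the selected ball, then $r_n|\tilde\theta-\theta|>R$, and the rescaled loss is at most $C(r_n|\tilde\theta-\theta|)^b$. The moment bound of order $b+1$ therefore gives
$$\limsup_n\sup_{\theta\in\bar U}\big[r_n^b\,\mathbb E_\theta\ell_\theta(\hat\psi-\psi(\theta))-(1-\eta)^{-b}V_R(\theta)\big]\le C_\eta/R.\tag{6}$$

**Conclusion.** Compare (6) with (a) at an arbitrary radius. This gives
$$V_R\le V\le(1-\eta)^{-b}V_R+C_\eta/R\quad\text{on }U.$$
Thus $V$ is bounded on $U$, and $V_R\to V$ uniformly there. Every point of $\Theta$ has an identifiable neighborhood, so $V$ is finite and continuous on $\Theta$.

A diagonal choice of $\eta$ and $R$ in (6) gives the estimators in (c). They prove the upper bounds in (b) and (c). The lower bounds follow from (a). ∎

## 4. Proof of Theorem 2

When $\gamma=0$, the partitions can be removed:
$$V_R=\inf_{K\ \kappa\text{-private on }L^1_0}\ \sup_{|h|\le R}\int\ell(t-Bh)\,K(dt\mid s_h).\tag{7}$$
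Indeed, the contraction $x\mapsto(\int_{A_j}x\,dP)_j$ sends $s_h$ to $Dh$, which gives "$\ge$". Conversely, $X_\Pi$ embeds isometrically in $L_0^1$ as step functions, with $Dh$ going to $\mathbb E[s_h\mid\Pi]$. Refining $\Pi$ and using (P1) and (P5) gives "$\le$".

### Part (a)

By the Hahn–Banach theorem, there is a linear functional $\Lambda$ on $\mathcal Y$ of norm $1/J$ that is the identity on $\mathbb R$. The kernel $x\mapsto\Lambda[x]+\xi_\kappa/J$ is $\kappa$-private by (P4). Its error is $\xi_\kappa/J$, which gives the upper bound.

The lower bound is an averaged form of the anti-concentration argument of [12]. Choose $h_*$ with $Bh_*=1$ and $\|h_*\|_\theta=J$. For a $\kappa$-private $K$, put $Q_u=K(\cdot\mid us_{h_*})$.

Apply (2) to a set $A$ and to its complement. The function $g(u)=Q_u(A)$ then satisfies
$$|g'|\le J\big(\kappa+(1-\kappa)\min(g,1-g)\big).$$
On the support of $\xi_\kappa$, its distribution function solves $F'=\kappa+(1-\kappa)\min(F,1-F)$. So either $g$ is constant or $F^{-1}\circ g$ is $J$-Lipschitz. Consequently,
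$$\|Q_{u-t}-Q_{u+t}\|\le\sup_y\,[F(y+2Jt)-F(y)]=\Pr(|\xi_\kappa|\le Jt).$$
Shifting the variable of integration gives
$$\begin{aligned}\frac1{2R}\int_{-R}^RQ_u\big((u-t,u+t]\big)\,du&=\frac1{2R}\int_{-R}^R(Q_{u-t}-Q_{u+t})\big((-\infty,u]\big)\,du+O(t/R)\\&\le\Pr(|\xi_\kappa|\le Jt)+O(t/R),\end{aligned}$$
uniformly in $K$. Integrate the complementary probabilities against $bt^{b-1}dt$ over a bounded interval. Let $R\to\infty$, and then enlarge the interval. This gives $V\ge\mathbb E|\xi_\kappa/J|^b$.

### Part (b), the formula

A feasible $f$ defines the $0$-private kernel $K(dt\mid x)=f(t-[x])\,dt$. Its risk at every $h$ is $\int\ell f$, so $V\le\int\ell f$.

For the converse we use Hunt–Stein averaging. By (7), choose $K_R$ with risk at most $V+1/R$ on $|h|\le R$. Define $\bar K_R(\cdot\mid x)$ as follows: draw $h$ uniformly from that ball, draw $t$ from $K_R(\cdot\mid x+s_h)$, and output $t-Bh$.

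This kernel is $0$-private, and $\int\ell\,d\bar K_R(\cdot\mid0)\le V+1/R$. Since $\bar K_R(\cdot\mid x)\le e^{\|x\|}\bar K_R(\cdot\mid0)$, the laws are tight for each $x$. By separability and (P1), a subsequence converges weakly for every $x$. The limit $K$ is $0$-private and satisfies $\int\ell\,dK(\cdot\mid0)\le V$.

A fixed translation changes the uniform law on a ball by $o(1)$ as $R\to\infty$. Hence $K(\cdot\mid x+s_h)$ is the translate of $K(\cdot\mid x)$ by $Bh$. In particular, $K$ factors through $\mathcal Y$.

Each $K(\cdot\mid y)$ is within a factor $e^{\|t\|_\psi}$ of its translate by $t$. Mollifying and passing to the limit shows that it has a continuous positive density $f_y$. Put $f(y)=f_{-y}(0)$. Then $f_y(t)=f(t-y)$, so $f$ is feasible and $\int\ell f\le V$.

### Part (b), the volume bound

Inequality (3) is a sharp form of the volume bound of Hardt and Talwar [16]. Restrict a feasible $f$ to $\mathbb R^k$, and set
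$$S_u=\{f>e^{-u}\},\quad v(u)=\operatorname{vol}(S_u)^{1/k},\quad c=\operatorname{vol}\{\|t\|_\psi\le1\}^{1/k},\quad c_\ell=\operatorname{vol}\{\ell\le1\}^{1/k}.$$
We have $S_{u+r}\supset S_u+\{\|t\|_\psi\le r\}$. When $S_u\ne\emptyset$, the Brunn–Minkowski inequality gives $v(u+r)\ge v(u)+cr$. For $j\ge2$ it follows that
$$\int v^je^{-u}du=\int e^{-u}\,d(v^j)\ge jc\int v^{j-1}e^{-u}du.$$
Also $\int v^ke^{-u}du=\int f=1$. Among sets of a given volume, sublevel sets of $\ell$ minimize the integral of $\ell$. Therefore
$$\int\ell f=\int e^{-u}\int_{S_u}\ell\ du\ \ge\ \frac k{k+b}\,c_\ell^{-b}\int v^{k+b}e^{-u}du\ \ge\ (c/c_\ell)^b(k)_b.$$

### Part (c)

Under the density proportional to $e^{-\|t\|_\psi}$, the norm has the Gamma$(k)$ law, whose $b$th moment is $(k)_b$. The exponential mechanism [17],
$$f(y)=e^{-\|y\|/2}\Big/\int e^{-\|y+t\|/2}dt,$$
is feasible and has risk $2^b(k)_b$. For a full categorical model $\mathcal Y=\mathbb R^k$, so $f\propto e^{-\|t\|_\psi}$ is feasible. The case $k=1$ is part (a).

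For strictness, suppose $V=(p)_b$, and let $f$ be a minimizer. Equality in the proof of (3) forces $v(u)=c(u-u_0)_+$ for some $u_0$. It also forces almost every $S_u$ to be a centered ball, up to a null set. Hence the 1-Lipschitz function $g=\log(f(0)/f)$ on $L^1_0$ satisfies $g(s_h)=\|s_h\|$.

Let $r\to\infty$ in the inequality $g(x)\ge\|rs_v\|-\|rs_v-x\|$. Since $P(s_v=0)=0$, we obtain
$$g(x)\ge\sigma(x):=\sup_{v\ne0}\tfrac12\int\operatorname{sign}(s_v)\,x\,dP.$$
Here $\sigma$ is a seminorm with $\sigma(s_h)=\|h\|_\theta$.

Fix $x$. The convex set $C_t=\{h:\sigma(x+s_h)\le t\}$ satisfies $\frac12(C_t-C_t)\subset\{\|h\|_\theta\le t\}$. By Brunn–Minkowski, $\operatorname{vol}C_t\le\operatorname{vol}\{\|h\|_\theta\le t\}$. Thus
$$\frac1{f(0)}=\int e^{-g(x+s_h)}dh\le\int e^{-\sigma(x+s_h)}dh\le\int e^{-\|h\|_\theta}dh=\frac1{f(0)}.$$
Equality forces $C_t\ne\emptyset$ for every $t>0$. So $\sigma(x+s_h)=0$ for some $h$.

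It follows that $\ker\sigma$ has codimension at most $p$. The functions $\operatorname{sign}(s_v)$ therefore span a finite-dimensional space. A basis chosen among them generates a finite partition on whose cells all of them are constant, so there are only finitely many of them.

However, $v\mapsto\operatorname{sign}(s_v)$ is a continuous, nonconstant map from the connected unit sphere into $L^1(P)$. Its image is infinite, a contradiction. ∎

## 5. Proof of Theorem 3

### 5.1 Lower bounds

Part (a) follows from (3). For (b), let $v$ be uniform on the unit sphere and let $g\sim N(0,I_p)$. By Jensen's inequality, the $p$th root of the volume ratio in (3) is
$$\big(\mathbb E\|v\|_\theta^{-p}\big)^{1/p}\ge\frac1{\mathbb E\|v\|_\theta}=\frac{\mathbb E|g|}{\mathbb E\|g\|_\theta}=\frac{\sqrt{2\pi}\,\mathbb E|g|}{\mathbb E|s|}\ge(1-o(1))\sqrt{2\pi}.$$

### 5.2 Plan and notation for the upper bounds

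The exponential mechanism loses a factor two because its normalizing constant depends on the data. The general extension theorem for private algorithms [18] loses the same factor.

We clip the residual of the input from the model, in the manner of Huber [19]. This makes the normalizing constant almost flat near the model. Farther away, we gradually pass probability to a crude fallback. That step is a smooth relative of propose–test–release [20].

We use two standard facts. Let $\mu\propto e^{-\Phi}$ be a probability measure on $\mathbb R^p$, with $\Phi-m|h|^2/2$ convex for some $m>0$.

- **(S1)** For Lipschitz $F$, we have $\mathbb E_\mu|F-\mathbb E_\mu F|\le Cm^{-1/2}\,\mathbb E_\mu|\nabla F|$, with $C$ absolute [21].
- **(S2)** The Wasserstein distance satisfies $W_2(\mu',\mu)\le m^{-1}\big(\mathbb E_{\mu'}|\nabla\log\frac{d\mu'}{d\mu}|^2\big)^{1/2}$. This combines the logarithmic Sobolev and Talagrand inequalities [22].

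For (a), put $\Omega_0=\{p/\log p\le|s|^2\le p\log p\}$. For (b), put $\Omega_0=\{\,\big||s|^2/p-1\big|\le\tau_p\}$, with $\tau_p\to0$ slowly enough that $P(\Omega_0)\to1$. In both cases $P(\{s\ne0\}\setminus\Omega_0)\to0$.

**From now on, all functions and integrals are restricted to $\Omega_0$.** Write $|x|_1=\int|x|\,dP$ and $\|x\|=\frac12|x|_1$. Restriction is a contraction, so by (7) it suffices to construct a $0$-private kernel on $L^1(\Omega_0)$.

Hölder's inequality on the full space gives $|h|\le A^2\,\mathbb E|h\cdot s|$. Further applications of Hölder's inequality give, for large $p$ and every $S\subset\Omega_0$,
$$\int_S|s_h|\le A\,P(S)^{3/4}|h|,\qquad |h|\le4A^2\|s_h\|,\qquad\|h\|_\theta\le(1+o(1))\|s_h\|,\tag{8}$$
$$\int_{\Omega_0\setminus S}s_h^2\ge\big(1-A^2P(S)^{1/2}-o(1)\big)|h|^2.\tag{9}$$

Let $\eta=\eta_p\to0$, with $\eta\ge1/\log p$. Define the seminorms
$$|x|_*=\inf_h\big(|h|+4A^2\|x-s_h\|\big),\qquad\rho(x)=\big(\|x\|^2+\eta^2|x|_*^2\big)^{1/2}.$$
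By (8), $|s_h|_*=|h|$. Also $|x|_*\le4A^2\|x\|$.

On the cone $0\le v\le4A^2\eta u$, the function $\sqrt{u^2+v^2}-u$ has $u$-derivative $O(\eta)$ and $v$-derivative at most one. Hence
$$\rho-\|\cdot\|\ \text{ is }O(\eta)\text{-Lipschitz}.\tag{10}$$

Put $I=\int e^{-\rho(s_h)}dh$, and define
$$Z(x)=I^{-1}\int e^{-\rho(x-s_h)}dh,\qquad \nu_x(dh)\propto e^{-\rho(x-s_h)}dh,\qquad\nu=\nu_0.$$
The function $Z$ is invariant under translation by $E=\{s_h:h\in\mathbb R^p\}$. The map $t\mapsto Z(tx)$ is even, and it is log-concave because marginals of log-concave functions are log-concave [23]. So $Z\le Z(0)=1$.

We compare $\nu$ with the measure $\mu\propto e^{-\Phi}$, where
$$\Phi(h)=\frac{\rho(s_h)^2}{2p}=\frac{\|s_h\|^2+\eta^2|h|^2}{2p}.$$
Facts (S1) and (S2) apply to $\mu$ with $m=\eta^2/p$.

Write $r=\rho(s_h)$. Then $r$ is Gamma$(p)$ under $\nu$, and $r^2/p$ is $\chi^2_p$ under $\mu$. Moreover $d\nu/d\mu=c\,e^{(r-p)^2/(2p)}$, where necessarily $c\le1$. Chebyshev's inequality gives
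$$\nu(\cdot)\le e^{t^2/2}\mu(\cdot)+t^{-2}\qquad(t>0).\tag{11}$$
So events of vanishing $\mu$-probability have vanishing $\nu$-probability.

### 5.3 The normalizing constant is flat on bounded residuals

For $\omega\in\Omega_0$ put $\beta(\omega)=\mathbb E_\mu|s(\omega)\cdot\nabla\Phi|$. Since $|\nabla\Phi|\le r/p$, we have $\mathbb E_\mu|\nabla\Phi|\le1$. Minkowski's inequality then gives $\int\beta^4\le A^4$. Define
$$H=\{\beta>p^{1/5}\},\qquad M=p^{3/4}.$$
Then $P(H)\le A^4p^{-4/5}$.

For a unit vector $a$, the density of $a\cdot h$ under $\mu$ is bounded by half its total variation, hence by $\frac12\mathbb E_\mu|a\cdot\nabla\Phi|$. Taking $a=s(\omega)/|s(\omega)|$ gives
$$\mu\big(|s_h(\omega)|\le t\big)\le\frac{t\,\beta(\omega)}{|s(\omega)|^2}\le t\,p^{-4/5}\log p\qquad(\omega\notin H).\tag{12}$$

**Lemma 5.** Fix $L$, and let $\mathcal C=\{y:\|y\|\le L,\ |y|\le2M\text{ pointwise}\}$. Uniformly over $y,y'\in\mathcal C$,
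$$|\log Z(y)-\log Z(y')|\le o(1)\,|y-y'|_1+\int_H|y-y'|.$$

*Proof.* We first show that $\|\nu_y-\nu\|\to0$ uniformly on $\mathcal C$.

Let $F(h)=\|s_h-y\|-\|s_h\|$, so that $|F|\le L$. For almost every $h$,
$$\nabla F(h)=\tfrac12\int\big(\operatorname{sign}(s_h-y)-\operatorname{sign}s_h\big)\,s\,dP.$$
The integrand vanishes outside $S_h=\{|s_h|\le|y|\}$. By (8), $|\nabla F(h)|\le AP(S_h)^{3/4}$. By (12) and Fubini's theorem,
$$\mathbb E_\mu P(S_h)\le P(H)+2Lp^{-4/5}\log p.$$
Jensen's inequality and (S1) now give
$$\mathbb E_\mu|F-\mathbb E_\mu F|=O\big(\eta^{-1}p^{1/2}\cdot p^{-3/5}\log p\big)=o(1).$$

By (10) and (11), the bounded function $\rho(s_h-y)-\rho(s_h)$ is within $o(1)$ of a constant with $\nu$-probability $1-o(1)$. Up to an additive constant, this function is $-\log(d\nu_y/d\nu)$. Hence $\|\nu_y-\nu\|\to0$.

The measure $\nu$ is symmetric. So, uniformly over $\omega\notin H$ and $y\in\mathcal C$,
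$$\big|\mathbb E_{\nu_y}\operatorname{sign}(y(\omega)-s_h(\omega))\big|\le2\|\nu_y-\nu\|+\nu\big(|s_h(\omega)|\le2M\big)=o(1).\tag{13}$$
The last step uses (11), (12) and $Mp^{-4/5}\log p\to0$.

Finally, put $z=y'-y$ and $y_t=y+tz\in\mathcal C$. By (10), for almost every $t\in[0,1]$,
$$\frac d{dt}\log Z(y_t)=-\tfrac12\int z(\omega)\,\mathbb E_{\nu_{y_t}}\operatorname{sign}(y_t(\omega)-s_h(\omega))\,dP+O(\eta)|z|_1.$$
Apply (13) outside $H$, bound the sign by one on $H$, and integrate in $t$. ∎

### 5.4 Clipping is almost free

Let $d(x)=\min_{u\in E}\|x-u\|$.

**Lemma 6.** Fix $L$. For large $p$ there is a map $T$ on $\{d<L\}$ with $T0=0$ and $T(x+u)=Tx+u$ for $u\in E$. Uniformly over $\|w\|,\|w'\|<L$, it satisfies
$$|Tw|\le2M,\qquad|Tw-Tw'|_1\le(1+o(1))|w-w'|_1,\qquad\int_H|Tw-Tw'|\le o(1)|w-w'|_1.$$

*Proof.* For a function $z$, let $c(z)$ be $z$ clipped to $[-M,M]$ outside $H$, and zero on $H$. The map
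$$h\mapsto-\int c(x-s_h)\,s\,dP$$
is the gradient of a convex function $Q_x$, which is Huber's criterion.

Let $\|w\|<L$ and $S_w=H\cup\{|w|>M/2\}$. Then $P(S_w)=O(p^{-3/4})$.

On the ball $|h|\le p^{1/5}$ we have $|s_h|\le p^{7/10}\sqrt{\log p}\le M/2$. For such $h$, no clipping occurs outside $S_w$. By (9), $Q_w$ is $\frac12$-strongly convex on that ball. Hölder's inequality gives
$$|\nabla Q_w(0)|\le A\Big(\int|c(w)|^{4/3}\Big)^{3/4}\le AM^{1/4}(2L)^{3/4}=O(p^{3/16})=o(p^{1/5}).$$
So $Q_w$ has a unique global minimizer $h(w)$, and it lies inside the ball.

We have $|\nabla Q_w-\nabla Q_{w'}|\le\sqrt{p\log p}\,|w-w'|_1$ everywhere. Strong convexity gives
$$|h(w)-h(w')|\le2\sqrt{p\log p}\,|w-w'|_1.$$

By translation, the minimizer $h(x)$ exists, is unique, and is equivariant on $\{d<L\}$. Define
$$Tx=s_{h(x)}+c(x-s_{h(x)}).$$
Then $T0=0$, $T$ is equivariant, and $|Tw|\le2M$.

Outside $S_w$ we have $Tw=w$. On $H$ we have $Tw=s_{h(w)}$. Elsewhere $Tw$ is the median of $w$, $s_{h(w)}-M$ and $s_{h(w)}+M$. Therefore, pointwise,
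$$|Tw-Tw'|\le|w-w'|\,\mathbf 1_{H^c}+|s_{h(w)-h(w')}|\,\mathbf 1_{S_w\cup S_{w'}}.$$
By (8), the last term has integral
$$O\big(p^{-9/16}\sqrt{p\log p}\big)\,|w-w'|_1=o(1)\,|w-w'|_1.\qquad∎$$

Apply Lemma 5, with $2L$ in place of $L$, to $Tw$ and $Tw'$. Since $Z$ is invariant under $E$,
$$\log Z\circ T\ \text{ is locally }o(1)\text{-Lipschitz on }\{d<L\}.\tag{14}$$

### 5.5 The mechanism

Fix $\alpha\in(0,1/20)$. Put $\chi(d)=1/(1+\alpha e^{\alpha d})$, so that $|\chi'|=\alpha\chi(1-\chi)$. Choose $L_0$ with $\chi(L_0)=1/8$. Let $\lambda(d)$ be $\alpha\log(d/L_0)$ clipped to $[0,1]$.

Take $T$ from Lemma 6 with $L=2L_0e^{1/\alpha}$, and define
$$\tilde Tx=(1-\lambda(d(x)))\,Tx+\lambda(d(x))\,x.$$
This equals $x$ when $d(x)\ge L/2$, so it is defined everywhere.

Lemma 6 gives $\|x-Tx\|\le(2+o(1))d(x)$, and we have $|\lambda'(d)|\le\alpha/d$. Hence, for large $p$, the map $\tilde T$ is locally $(1+3\alpha)$-Lipschitz. It is then globally Lipschitz with the same constant.

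On input $x$, output $h$ with density $g_1+g_2$, where
$$g_1(h\mid x)=\chi(d(x))\,\frac{e^{-\rho(\tilde Tx-s_h)}}I,\qquad g_2(h\mid x)=q(x)\,\frac{e^{-\rho(x-s_h)/5}}{\int e^{-\rho(x-s_{h'})/5}dh'},$$
and
$$q(x)=1-\chi(d(x))\,Z(\tilde Tx).$$
Since $Z\le1$, we have $q\ge1-\chi\ge\alpha/2$. So $g_1+g_2$ is a probability density.

**Privacy.** By (10), $\log g_1(h\mid\cdot)$ is $(1+5\alpha)$-Lipschitz for large $p$.

The local Lipschitz constant of $\log q$ is at most
$$\alpha+\frac\chi{1-\chi}\operatorname{Lip}_{\rm loc}(\log Z\circ\tilde T).$$
Where $d<L_0$, we have $\tilde T=T$, and this is $\alpha+o(1)$ by (14). Where $d\ge L_0$, it is at most $\alpha+(1+4\alpha)/7$. Both bounds are below $1/2$.

Therefore $\log g_2(h\mid\cdot)$ has Lipschitz constant at most $\frac12+\frac25+o(1)<1$. It follows that $\log(g_1+g_2)$ is $(1+5\alpha)$-Lipschitz in $x$. Dividing the input by $1+5\alpha$ and multiplying the output by $1+5\alpha$ gives a $0$-private kernel.

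**Risk.** For $x\in E$ we have $d(x)=0$, $\tilde Tx=x$ and $Z(x)=1$. Before rescaling, the error is a draw from $\nu$ with probability $1/(1+\alpha)$. Otherwise it is five times such a draw. By (7), for large $p$,
$$V\le(1+5\alpha)^b(1+5^b\alpha)\int\ell\,d\nu.\tag{15}$$

For part (a), (8) gives
$$\int\|h\|_\theta^b\,d\nu\le(1+o(1))\int\rho(s_h)^b\,d\nu=(1+o(1))(p)_b.$$
Letting $p\to\infty$ and then $\alpha\to0$ in (15) proves (a).

### 5.6 The Fisher metric

By (15), it remains to show that $|h|/p\to\sqrt{2\pi}$ in $\nu$-probability. Convergence of moments then follows from $|h|\le4A^2\rho(s_h)$ and the Gamma law of $\rho(s_h)$.

Let $g\sim N(0,I_p)$, and put
$$v(g)=\nabla_g\|s_g\|=\tfrac12\int\operatorname{sign}(s_g)\,s\,dP.$$
Then $|v|\le\frac12$. Since $|s|=(1+o(1))\sqrt p$ on $\Omega_0$,
$$\mathbb E\,[g\cdot v(g)]=\mathbb E\|s_g\|=(1+o(1))\sqrt{p/2\pi}.\tag{16}$$

Two standard normal variables with correlation $t$ have sign correlation $\frac2\pi\arcsin t$. Also $t\arcsin t\le t^2+t^4$. Writing $s'=s(\omega')$, we obtain
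$$\mathbb E|v(g)|^2\le\frac1{2\pi}\iint\Big(\frac{(s\cdot s')^2}{|s||s'|}+\frac{(s\cdot s')^4}{|s|^3|s'|^3}\Big)\le\frac{1+o(1)}{2\pi}.\tag{17}$$
Here we used $\iint(s\cdot s')^2\le p$ and $\iint(s\cdot s')^4\le A^4\int|s|^4=O(p^2)$.

Expanding the square and using (16) and (17) gives $\mathbb E|v(g)-g/\sqrt{2\pi p}|^2\to0$. The Gaussian Poincaré inequality gives $\operatorname{Var}\|s_g\|\le\frac14$. Hence
$$\Delta_p^2:=\mathbb E\Big|\frac{\|s_g\|\,v(g)}{\sqrt p}-\frac g{2\pi\sqrt p}\Big|^2\to0.$$
This quantity does not involve $\eta$, so we may choose $\eta=\max(1/\log p,\ \Delta_p^{1/4})$.

Define $\sigma$ by $\sigma^{-2}=(2\pi)^{-1}+\eta^2$, and let $\mu'$ be the law of $\sigma\sqrt p\,g$. At $h=\sigma\sqrt p\,g$,
$$\nabla\log\frac{d\mu'}{d\mu}(h)=\nabla\Phi(h)-\frac h{\sigma^2p}=\sigma\Big(\frac{\|s_g\|\,v(g)}{\sqrt p}-\frac g{2\pi\sqrt p}\Big).$$
By (S2),
$$W_2(\mu',\mu)\le p\,\sigma\Delta_p/\eta^2=o(p).$$
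Under $\mu'$ we have $|h|/p\to\sqrt{2\pi}$ in probability. The same therefore holds under $\mu$, and by (11) under $\nu$. This proves (b). ∎

## 6. Proof of Proposition 4

We may center $\varphi$ and assume that $r^2=\mathbb E|\zeta|^2$ is finite. There is a subspace $F$ of dimension at least $p/2$ such that $\mathbb E(a\cdot\zeta)^2\le2r^2/p$ for every unit vector $a\in F$. Let $\varphi_F$ and $\zeta_F$ be the projections onto $F$. Let $\mathcal C$ be the closure of
$$\Big\{\int\varphi_F\,x\,dP:\ x\in L^1_0,\ \|x\|\le1\Big\}.$$

Taking $x=\mathbf 1_S/P(S)-1$ shows that the average of $\varphi_F$ over any set $S$ of positive probability lies in $\mathcal C$. Since $\mathcal C$ is closed and convex, $\varphi_F\in\mathcal C$ almost surely. Hence
$$p/2\le\dim F=\mathbb E[\varphi_F\cdot s]\le\mathbb E\sup_{c\in\mathcal C}c\cdot s.\tag{18}$$

For $c\in\mathcal C$ and $j>0$, privacy implies that the laws of $\zeta_F+jc$ and $\zeta_F$ are within a factor $e^j$. Taking $j=1$ and comparing means gives
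$$|c|\le(e-1)\sqrt{2r^2/p}\le3r/\sqrt p.$$

By Markov's inequality and privacy, $\zeta_F$ lies within $2r$ of $jc$ with probability at least $\frac34e^{-j}$. These events are disjoint for points $c$ more than $4r/j$ apart. So $\mathcal C$ has a $(4r/j)$-net with at most $2e^j$ points.

The standard bound for a maximum of Gaussian variables shows that the right side of (18) is at most
$$\frac{3r}{\sqrt p}\sqrt{2\log(2e^j)}+\frac{4r\sqrt p}j.$$
For $j=p^{2/3}$ this is $O(rp^{-1/6})$. Therefore $r^2\ge c\,p^{7/3}$. ∎
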